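\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\noindent\textit{Proof}:\ }{\hfill$\blacksquare$\medskip}
\newcommand{\bfi}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\Sg}{\mathcal S}
\newcommand{\X}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}

\title{Finite time blow-up for the averaged Euler\\ equation of order two}
\author{Claude}
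\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three dimensional averaged Euler equation with filter
$(1-\alpha^2\Delta)^2$ has smooth finite energy solutions that become singular in
finite time, without force or boundary. Hence the right invariant $H^2$ metric on
the group of volume preserving diffeomorphisms is geodesically incomplete. Two is
the largest integer order for which this can happen.
\end{abstract}

\section{Introduction}

By the work of \cite{Ar} and \cite{EM}, an ideal fluid moves along geodesics of the
group of volume preserving diffeomorphisms. If the kinetic energy is replaced by an
$H^k$ norm, the geodesic equation becomes
\begin{equation}\label{E}
\partial_tv+\nabla_uv+(\nabla u)^Tv=-\nabla p,\qquad
v=(1-\alpha^2\Delta)^ku,\qquad \operatorname{div}u=0 .
\end{equation}
The case $k=0$ is the Euler equation, and $k=1$ is the LAE-$\alpha$ equation of
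\cite{HMR}. For $k=1$ the geodesic spray is smooth (\cite{Sh}), and \cite{GR} showed
that the flow is a Poisson map. These results are local in time. All the equations
\eqref{E} conserve energy and obey Kelvin's circulation theorem. The basic question
about them is how much averaging is needed to make the flow global in dimension
three.

For $k\ge3$ the energy controls $\nabla u$ and all solutions are global
(\cite{MM}). For $k=0$, blow-up from smooth data was announced by OpenAI in 2026;
see \cite{Zh} and \cite{ABC}. For $k=1$ the problem is discussed in \cite{HL} and
\cite{KLMP}. We know of no published example of blow-up from smooth finite energy
data for any $k\ge1$. Two results are close to ours. Without the volume constraint,
\cite{BPV} proved blow-up for $k=2$ by radial compression, which incompressibility
excludes. \cite{T2} proved blow-up for some incompressible models with a
circulation theorem, using operators designed for the purpose.

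The goal of this paper is to settle the case $k=2$.

\begin{theorem}\label{main}
Let $k=2$ and $\alpha>0$. On $\R^3$ and on $\mathbb T^3$ there is an odd divergence
free $u_0\in H^\infty$, with $\curl v_0$ smooth and compactly supported, whose
solution of \eqref{E} is smooth on an interval $[0,T)$, $T<\infty$, and satisfies
\[
\int_0^T|\nabla u(0,t)|\,dt=\infty .
\]
\end{theorem}

Multiplying $u_0$ by a constant only rescales time, so $u_0$ may be arbitrarily
small. Together with \cite{MM} we obtain the following.

\begin{corollary}
Let $k\ge2$ be an integer. The right invariant $H^k$ metric on the group of volume
preserving $H^\infty$ diffeomorphisms of $\R^3$ is geodesically complete if and
only if $k\ge3$.
\end{corollary}

Our method does not apply to $k=1$, and it says nothing about the stability of the
singularity.

The main obstacle is Kelvin's theorem. For $k=2$, a velocity gradient $s$ at scale
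$b$ requires circulation of order $s/b^2$, while smooth data carry almost none at
small scales. Vortex tubes must therefore be folded onto themselves a great many
times. Our solution consists of infinitely many \emph{generations}. Each one runs a
long program near the origin. The program coils an array of very weak smooth vortex
rings, all at once, and assembles them into the next generation, which is smaller
and faster. The process closes because a program of length $m^5$ can handle any
fixed power of $m$ rings.

Blow-up through a self-replicating fluid machine was proposed by \cite{T1}. We also
borrow the addition of weak strains from many scales (\cite{KS}, \cite{El}), the
construction by successive layers (\cite{CMZ}), the stretch-twist-fold dynamo
(\cite{VZ}) in the form of Smale's solenoid, the appearance of polynomial maps by
rescaling near a tangency (\cite{Tu}), the density of products of shears
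(\cite{An}), and reversible computation with three registers (\cite{BC}).

The paper is organized as follows. Section 2 determines which strains can be
generated by momentum that is carried in and out by a linear hyperbolic flow.
Section 3 defines a compact convex class of velocity fields. Given a field in this
class, Section 4 constructs transported momenta that generate a field in the same
class. Section 5 shows how a program is executed, and Section 6 supplies the
programs. Section 7 produces each generation from smooth data. Section 8 concludes
with a fixed point argument.

\medskip

We end the introduction with the form of the equation that we use. By a dilation,
$\alpha=1$. We identify one-forms and vector fields. Let $K$ be the kernel of
$\mathcal P(1-\Delta)^{-2}$, where $\mathcal P$ is the Leray projector. If a
one-form $w$, the \bfi{momentum}, is transported by the flow of $u=K*w$, then $u$
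solves \eqref{E}. Momenta that differ by a gradient give the same velocity and are
called \bfi{equivalent}. On $\R^3$ we have $K*w=\curl(\Psi*\curl w)$, where
\[
4\pi\Psi=\frac{1-e^{-|x|}}{|x|}-\frac{e^{-|x|}}2
=\frac12-\frac{|x|^2}{12}+\frac{|x|^3}{24}+\cdots .
\]
Everything will take place in a small fixed ball $\Omega$ about $0$, where the
periodic kernel differs from this one by a smooth even function. In both cases $K$
is even and
\begin{equation}\label{K}
|\nabla^iK(x)|\le C_i|x|^{1-i}\quad(i\ge1),\qquad
\|\nabla^2K*w\|_\infty\le C\|\curl w\|_{L^1}.
\end{equation}
In particular $\nabla K*w$ is bounded by a constant times the \bfi{mass}, that is,
the total variation, of $w$. As $b\to0$, the function $b^{-1}(K(bx)-K(0))$ converges
smoothly away from $0$ to the homogeneous kernel $K_0$ with symbol
$\mathcal P(\xi)|\xi|^{-4}$. Finally, suppose that $q=\curl w$ is supported in a
ball with center $x_0$. Taking cones over the vortex lines shows that $w$ is
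equivalent to a measure on that ball with
\begin{equation}\label{cone}
\text{mass}\le\int|x-x_0|\,|q|\,dx,\qquad
\text{total momentum}=\frac12\int(x-x_0)\times q\,dx .
\end{equation}

\section{Momentum in a linear flow}

Put $\kappa=10^{-3}$, $A_0=\diag(2,-1+\kappa,-1-\kappa)$ and $D(t)=e^{tA_0}$. A
\bfi{background} is a function $A\in L^\infty(\R,\mathfrak{sl}_3)$ with
$|A-A_0|\le\kappa/10$ for large $|t|$. Let $F'=AF$, $F(0)=I$. We use the roughness
of exponential dichotomies (\cite{Co}): a splitting by growth rates persists under
$L^\infty$-small perturbations, with nearby rates and smooth dependence.

Let the unit vector $\ee$ span the solutions that decay at $-\infty$, and let the
unit covector $\nn$ annihilate those that decay at $+\infty$. Likewise, let
$\tilde\ee$ span the solutions of fastest decay at $+\infty$, and let $\tilde\nn$
annihilate those that are not of fastest growth at $-\infty$. A subscript $t$
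denotes transport, so $\ee_t=F(t)\ee$ and $\nn_t=F(t)^{-T}\nn$. We fix signs so that
the first components of $\ee_t,\nn_t$ and the third components of
$\tilde\ee_t,\tilde\nn_t$ are positive at the relevant end. The two \bfi{angles} are
\[
\vt_1[A]=\nn\cdot\ee,\qquad \vt_2[A]=\tilde\nn\cdot\tilde\ee .
\]
At a zero of $\vt_1$, variation of constants gives
$d\vt_1(B)=\int\nn_t\cdot B\ee_t\,dt$. At a zero of $\vt_2$ it gives
$d\vt_2(B)=-\int\tilde\nn_t\cdot B\tilde\ee_t\,dt$.

A \bfi{profile} is a function $g\in C_c^\infty$ whose support avoids
$\nn^\perp\cup\R\ee$. It defines two equivalent momenta
\begin{equation}\label{wpm}
w^+=(\ee\cdot\nabla g)\,\nn,\qquad w^-=w^+-\vt_1\nabla g .
\end{equation}
The mass of $w^+_t$ is $O(e^{-1.9t})$ for $t\ge0$. Since $w^-$ annihilates $\ee$, the
mass of $w^-_t$ is $O(e^{-0.9|t|})$ for $t\le0$. Thus the velocity generated by this
momentum decays in both time directions. Its gradient at the origin is the
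\bfi{signal}
\begin{equation}\label{signal}
\Sg_Ag(t)=\int\nabla K_0(-Fx)\,F^{-T}w^\pm(x)\,dx
=c\int\frac{\mathcal P(\xi_t)\nn_t\otimes\xi_t}{|\xi_t|^4}\,
(\ee\cdot\xi)\,\hat g(\xi)\,d\xi ,
\end{equation}
where $\xi_t=F(t)^{-T}\xi$. Its third derivative at the origin is denoted by
$\Sg^3_Ag(t)$.

By the first formula, $\Sg_Ag$, $\partial_t\Sg_Ag$ and $\Sg^3_Ag$ are
$O(e^{-|t|/2})$. With this weight they are locally Lipschitz functions of
$A\in L^\infty$, because a change of size $\delta$ in $A$ changes $F(t)x$,
$x\in\operatorname{supp}g$, by at most $C\delta e^{0.2|t|}|F(t)x|$. By the second
formula,
\begin{equation}\label{swirl}
\omega(\Sg_Ag(t))\perp\nn_t,
\end{equation}
where $\omega(B)$ is the axial vector of the antisymmetric part of $B$.

Let $\X$ be the Banach space of continuous $B:\R\to\mathfrak{sl}_3$ with
$\br t^2|B(t)|\to0$. We say that $A\in A_0+\X$ has \bfi{type 1} if
$A=\diag(A',A_{33})$ and $S:=\Sym A'-A_{33}I>\kappa$. It has \bfi{type 2} if
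$A=\diag(A_{11},A')$ and $A_{11}I-\Sym A'>\kappa$. Here $A'$ is a $2\times2$ block.

\begin{lemma}\label{dense}
$(1)$ If $A$ has type 1 and $\vt_1\ne0$, the signals are dense in
$\{B\in\X\mid\omega(B(t))\perp\nn_t\}$.\\
$(2)$ If $A$ has type 2, their closure contains every symmetric $B\in\X$ with the
same block form.\\
$(3)$ If $A$ has type $i$ and $\vt_i=0$, then $d\vt_i(\Sg_Ag)\neq0$ for some $g$.\\
$(4)$ If $A$ has type 1 and $\vt_1=0$, the following map is onto $\R^3/\R\ee$:
\[
\Lambda(g)=\frac16\int F(t)^{-1}\Sg_A^3g(t)(\ee_t,\ee_t,\ee_t)\,dt\pmod{\ee}.
\]
\end{lemma}
\begin{pf}
We use the following fact. Let $\lambda:\R\to(0,\infty)$ be a $C^1$ diffeomorphism.
Let $a,b$ be measures with $\int(z+\lambda)^{-2}a=\int(z+\lambda)^{-3}b$ for all
$z>0$, both integrals converging absolutely. Then
\begin{equation}\label{stj}
b=r|\lambda'|\,dt,\qquad r(t)=2a(\{\lambda<\lambda(t)\}).
\end{equation}
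This follows from Fubini's theorem and the injectivity of the Stieltjes transform.

Let $B(dt)$ be a matrix valued measure in $\X^*$ that annihilates all signals. It is
defined modulo multiples of $I$. By \eqref{signal}, its pairing with $\Sg_Ag$ has the
form $\int Z\cdot\nabla g$, with $Z$ bounded and continuous away from $0$. The
divergence of such a field cannot be concentrated on a plane and a line. Hence the
pairing vanishes for every $g\in C^\infty_c$, and
\begin{equation}\label{ann}
\int|\xi_t|^{-4}\,\nn_t\cdot\mathcal P(\xi_t)B(dt)\xi_t=0
\qquad\text{if }\ee\cdot\xi\neq0,\ \xi\notin\R\nn .
\end{equation}
Fubini's theorem applies here because
$|\ee\cdot\xi|\,|\mathcal P(\xi_t)\nn_t|\le Ce^{-0.9|t|}|\xi|$ by \eqref{wpm}, and
$\int_{S^2}|\xi_t|^{-3}=4\pi$.

Let $A$ have type 1. Normalize $B_{33}=0$ and let $B'$ be the upper block. Write
$\xi_t=(\zeta_t,\mu\xi_3)$ with $\mu=\exp(-\int_0^tA_{33})$. The function
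$\lambda=|\zeta_t|^2/\mu^2$ satisfies $\lambda'=-2S(\zeta_t)/\mu^2$, where
$S(\zeta)=\zeta\cdot S\zeta$. The part of \eqref{ann} that is even in $\xi_3$ has the
form considered above, with $z=\xi_3^2$ and
\[
a=\mu^{-4}\nn_t\cdot B'\zeta_t,\qquad
b=\mu^{-6}(\nn_t\cdot\zeta_t)(\zeta_t\cdot B'\zeta_t).
\]
So $(\nn_t\cdot\zeta_t)(\zeta_t\cdot B'\zeta_t)=2\mu^4rS(\zeta_t)\,dt$, and $r$ is
linear in $\zeta$. Since $S$ is definite, it follows that $\Sym B'=c(t)S\,dt$ and
$2r=\mu^{-4}c\,\nn_t\cdot\zeta_t$. This proves (3) for $i=1$, because
$\Sym(\nn_t\otimes\ee_t)$ is indefinite.

Now take $\zeta=\nn$. The relation $dr=-2a$ becomes $r'=2r\lambda'/\lambda$, so
$c(t)$ is a constant times $|\nn_t|^2$. If $\vt_1\neq0$, then $\nn_t$ grows
exponentially at $-\infty$, and the constant is zero. Then $r=0$, $a=0$ and $B'=0$.

For the odd part put $\beta=(B_{13},B_{23})$ and $\beta'=(B_{31},B_{32})$. Now
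\[
a=\mu^{-3}\nn_t\cdot\beta,\qquad
b=\mu^{-5}(\nn_t\cdot\zeta_t)\,(\beta+\beta')\cdot\zeta_t .
\]
Here $r$ is independent of $\zeta$, so \eqref{stj} forces $r=0$, $\beta'=-\beta$ and
$\beta\perp\nn_t$. Thus $B$ is antisymmetric with axis $\nn_t$. The Hahn-Banach
theorem gives (1).

Let $A$ have type 2. Normalize $B_{11}=0$ and write $\xi_t=(\mu\xi_1,\zeta_t)$. The
part of \eqref{ann} that is odd in $\xi_1$ has $a=0$ and
$b=\mu^{-4}\zeta_t\cdot B'\zeta_t$. Hence $\Sym B'=0$, which gives (2), and (3) for
$i=2$.

For (4), suppose that the covector $\beta=\beta_1\nn+\beta_2e_3$ annihilates the
range of $\Lambda$. The function
$\int\beta_t\cdot\nabla^3K_0(Fx)(\ee_t,\ee_t,\ee_t)\nn_t\,dt$ is continuous for
$x\neq0$, since $\ee_t$ and $\nn_t$ now decay at both ends. It is homogeneous of
degree $-2$ and constant on lines parallel to $\ee$, so it vanishes. Its Fourier
transform gives $\int|\xi_t|^{-4}\beta_t\cdot\mathcal P(\xi_t)\nn_t\,dt=0$. The even
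part is $\beta_1$ times a positive number. The odd part has $a=0$ and
$b=\beta_2\mu^{-4}\nn_t\cdot\zeta_t\,dt$. So $\beta=0$.
\end{pf}

The next lemma reaches a tangency by adding signals to the background.

\begin{lemma}\label{path}
For $i=1,2$ there is a path $A^i_\theta$, $0\le\theta\le1$, of backgrounds of type
$i$ with
\[
A^i_0=A_0,\qquad\partial_\theta A^i_\theta=\Sg_{A^i_\theta}\,g^i_\theta .
\]
Here $g^i_\theta$ is a piecewise continuous combination of finitely many functions,
each used on a compact set of $\theta$ on which it is a profile. The angle $\vt_i$
is positive for $\theta<1$ and has a simple zero at $\theta=1$. The other angle
equals $1$, and $|A^2_\theta-A_0|\le3\kappa$.
\end{lemma}
\begin{pf}
Let $Q(t)$ be a rotation of the $(x_i,x_{i+1})$ plane whose angle increases slowly
from $0$ to $\pi$ on a compact interval. Put $\Gamma=QA_0Q^{-1}-A_0$. The backgrounds
$A_0+\theta\Gamma$ have type $i$. In the rotating frame $A_0+\Gamma$ is a small
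perturbation of $A_0$, so $\vt_i[A_0+\Gamma]<0$.

Averaging a profile with its mirror image makes its signal block diagonal. Fix a
small $\gamma$. Lemma \ref{dense} and a locally Lipschitz partition of unity give
such profiles $g_A$, with $\|\Sg_Ag_A-\Gamma\|_\X<\gamma$, on the set of backgrounds
of type $i$ with $\vt_i>0$. The solution of $\partial_\theta A=\Sg_Ag_A$ stays within
$\gamma$ of $A_0+\theta\Gamma$. Before $\theta=1$ it therefore converges to a
background with $\vt_i=0$. Shortly before that point, switch to a fixed profile
given by Lemma \ref{dense}(3). Then reparametrize.
\end{pf}

\begin{lemma}\label{feedback}
There is a signal $B_0$ with $\int B_0\,dt=A_0$ and the following property. For all
small $\delta$ there is a weak-$*$ continuous map $A\mapsto g[A]$ on
$\{\|A-A_0\|_\infty\le\delta\}$, with values in a fixed bounded finite dimensional
set of profiles, such that $\|\Sg_Ag[A]-B_0\|_\X\le\delta/100$.
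\end{lemma}
\begin{pf}
The signals of $A_0$ are dense in $\X_0=\{\omega_1(B)=0\}$. So for any $\gamma>0$
there is $B_0=\Sg_{A_0}g_0$ with integral $A_0$ and
$|\omega(B_0)|\le\gamma\br t^{-2}$. The functions $E=\delta^{-1}(\Sg_Ag_0-B_0)$ lie in
a compact subset of $\X$ that is independent of $\delta$. By \eqref{swirl},
$|\omega_1(E)|\le C(\gamma+C_\gamma\delta)\br t^{-2}$ with an absolute constant $C$.
Fix $\gamma$ small. A finite partition of unity gives profiles $g_E$, continuous in
$E$, with $\|\Sg_{A_0}g_E-E\|_\X\le1/200$. Put $g[A]=g_0-\delta g_E$. The remaining
error is $O(\delta^2)$.
\end{pf}

We need two more families. The eigenvalues of $A_0$ are distinct. Hence for
$c\in\mathfrak{sl}_3$ there is a \emph{symmetric} $B^c\in\X$, supported in $(0,1)$ and
linear in $c$, with $\int D(-t)B^cD(t)\,dt=c$. By Lemma \ref{dense} we can choose
profiles $g^c$ and $g^d$, linear in $c$ and in $d\in\R^3/\R\ee$, such that
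\begin{equation}\label{gc}
\|\Sg_{A_0}g^c-B^c\|_\X\le10^{-4}|c|,\qquad
\Lambda(g^d)=d\ \text{ for the background }A^1_1 .
\end{equation}

\section{The class of velocity fields}

The constants are chosen in the following order. First come
$c_0,C_0,C_1,C_2,C_3,C_4$, which depend only on the objects of Section 2. Then come
a small $\ve$, a large integer $T_0$, and a small $\eta$ with $1/\eta\in\mathbb N$.
Last come integers $q_0\ll q_1\ll q_2\ll q_3\ll q_4$ and a large odd integer $m_0$.
Put
\[
R=\log(1/\eta),\quad l=\log R,\quad L_0=\eta^{-2},\quad\lambda=e^{2L_0},\quad
m_{n+1}=m_n^6 .
\]
Note that $\eta R^C\to0$ for every $C$. Until Lemma \ref{poly}, constants $C$ are
independent of $\eta$, and $o(1)$ refers to $\eta\to0$.

\paragraph{Levels.} A \bfi{level} $j$ has a radius $b_j$ and a rate $s_j$. Put
$S_{-1}=1$. \bfi{Generation} $n\ge0$ consists of the following levels, listed by
decreasing radius.
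\begin{itemize}
\item $J_n$ \bfi{accelerating} levels, of rates $S_{n-1}(1+\eta)^i$, $0\le i<J_n$.
Here $J_n$ is the least integer with
$S_n:=S_{n-1}(1+\eta)^{J_n}\ge m_n^{31}S_{n-1}$.
\item $1/\eta$ \bfi{steering} levels, of rate $S_n$.
\item $1/\eta$ \bfi{turning} levels, of rate $S_n$, labelled
$\theta=0,\eta,\dots,1-\eta$.
\item One \bfi{cubic} level, of rate $S_n$.
\end{itemize}
The first radius is $\rho_n$. Consecutive radii have ratio $e$, except that the last
ratio is $C_4$. The \bfi{core} is the ball $|x|\le r_n$, where $r_n$ is $c_0$ times
the last radius. The \bfi{core units} are the length $r_n$ and the time $1/S_n$. Put
$\rho_0=m_0^{-q_0}$. For $n\ge1$ and $m=m_n$ put
\begin{equation}\label{scales}
\delta_1=e^{-q_4m},\qquad\delta_2=m^{-q_2},\qquad
\rho_n=m^{-q_0}\lambda^{-k_n}\delta_2\,r_{n-1},
\end{equation}
where $k_n$ is the least multiple of $4$ with $\lambda^{k_n}\ge\delta_2^{-5}$.

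\paragraph{The schedule.} The accelerating levels of a generation are switched on at
times $\tau_j$, with $\tau_{j+1}=\tau_j+1/s_j$. The last switch of generation $0$ is
at time $0$. After the last switch of generation $n-1$ come, in its core units, a
pause of length $1/\eta$, a \bfi{program} $[t_n^-,t_n^+]$ of length at most $m_n^5$,
and another pause of length $1/\eta$. Then the first level of generation $n$ is
switched on. These times accumulate at some $T$, and
\begin{equation}\label{time}
T-t_n^+\le C/(\eta S_{n-1}),\qquad T\le C/m_0 .
\end{equation}

A program is a sequence of \bfi{steps} $(i,L)$, with $i\in\{1,2\}$ and $L\ge2L_0$. A
step consists of $L-L_0$ unit intervals, called \bfi{blocks}, then a \bfi{window} of
length $2T_0$, then $L_0$ more blocks. The center of the window is an \bfi{event} of
type $i$. Some events of type 1 are \bfi{marked}.

The programs are listed in Section 7 and do not depend on the unknowns introduced
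below. The program $[t_n^-,t_n^+]$ ends with $k_n$ \bfi{waiting steps} $(2,2L_0)$.
These begin at the \bfi{birth time} $t_n^b$ of generation $n$. Let $H_n(t)=\lambda^k$
on the $k$-th waiting step from the end, and $H_n=1$ after $t^+_n$. For $n=0$, let
$t_0^b=t_0^+$ be the first switching time.

The intended strain rate at radius $\rho$ is
\[
\sigma(\rho,t)=1+\sum\{\eta s_j\mid j\text{ accelerating},\ b_j>\rho,\ \tau_j\le t\}.
\]
We write $\sigma_j=\sigma(b_j,t)$. The logarithm of $\sigma$ changes by $O(\eta)$ when
$\log\rho$ changes by $1$, or $t$ by $1/\sigma$.

\paragraph{Unknowns.} There are three kinds of \bfi{controls}: $c\in\mathfrak{sl}_3$
with $|c|\le\ve$ for each block, $c'\in[-\frac12,\frac12]$ for each event, and $d$ in
the unit disc for each marked event. The other unknowns are odd divergence free
fields $u_a,u_j,E_n$ on $\Omega\times[t_0^b,T)$, measurable in time. The total
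velocity is
\[
u=u_a+\sum_ju_j+\sum_nE_n .
\]

Fix a smooth odd momentum $w_a$, supported in an annulus well inside $\Omega$, with
$\nabla K*w_a(0)=A_0$. It exists because no nonzero trace free matrix annihilates
$\nabla K_0$. We require $u_a=K*w_a$ for $t<0$. For $t\ge0$ we require $u_a-K*w_a$ to
have norm at most $\eta$ in $W^{2,\infty}(\Omega)$, and in $W^{5,\infty}$ of a fixed
ball about $0$ disjoint from the annulus.

Let $j$ belong to generation $n$. We require $u_j=0$ before $t_n^b$. Put
\[
\phi_0(\rho)=\min(\rho,\rho^{-1})^{1/4},\quad
\phi(\rho)=\phi_0(\rho)+l^{-1/2}\big(\phi_0(\rho/R)+\phi_0(\rho/R^2)\big),\quad
\varrho=\frac{|x|}{b_j}+H_n .
\]
After $t_n^b$ we require
\begin{align}
&|\nabla u_j(x)-\nabla u_j(x')|\le C_0\eta\sigma_j\,\phi(|x|/b_j)
\qquad(|x|\le|x'|\le e|x|),\tag{L1}\\
&|\nabla u_j|\le R^{C_0}\eta\sigma_j\varrho^{-1/4},\qquad
b_j|\nabla^2u_j|\le R^{C_0}\eta\sigma_j\varrho^{-21/20},\tag{L2}\\
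&|\nabla^iu_j|\le C_0\eta\sigma_jb_j^{1-i}\qquad(1\le i\le5,\ |x|\le c_0b_j),\tag{L3}\\
&\Big|\frac{\nabla u_j(0,t)}{\eta s_j}-\int B(t')\,\pi_j(dt_0)\Big|
\le\ve_j\int\br{t'}^{-2}\pi_j(dt_0),\qquad t'=s_j(t-t_0).\tag{L4}
\end{align}
The measure $\pi_j$ of \bfi{activation times}, the signal $B$ and the tolerance
$\ve_j$ are given in the table. The controls and the type $i$ are those attached to
$t_0$. The last column is used in Section 4.
\begin{center}\small
\begin{tabular}{lllll}
level&$\pi_j$&$B$&$\ve_j$&profile\\ \hline
accelerating&$s_jdt_0$ on $[\tau_j,T+\eta^{-1/2}/s_j]$&$B_0$&$\ve^2/50$&$g[A]$\\
steering&counts starts of blocks&$B^c$&$2\cdot10^{-4}\ve$&$g^c$\\
turning, $\theta\le1-C_3\ve$&counts events&$\partial_\theta A^i_\theta$
&$2C_1C_2\ve e^{2C_2\theta}$&$g^i_\theta$\\
turning, $\theta>1-C_3\ve$&counts events&$(1+c')\partial_\theta A^i_\theta$
&$\sqrt\ve$&$(1+c')g^i_\theta$\\
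cubic&counts marked events&$\Sg_{A^1_1}g^d$&$\sqrt\ve$&$g^d$
\end{tabular}
\end{center}
For the cubic level we also impose (L4) on $b_j^2\nabla^3u_j(0,t)$, with $\Sg^3$ in
place of $\Sg$. The constant $C_2$ is a Lipschitz constant for the maps
$A\mapsto\Sg_Ag^i_\theta\in\X$ near $A^i_\theta$.

The \bfi{remainders} $E_n$ vanish for $t<0$. For $t\ge0$ and $m=m_n$ we require the
following.
\begin{itemize}
\item[(R1)] Before $t_n^-$: $|\nabla E_n|+|\nabla^2E_n|\le e^{-m}$.
\item[(R2)] On $[t_n^-,t_n^b)$, in the core units of generation $n-1$:
$|\nabla E_n|\le\delta^{4/3}$ and $|\nabla^2E_n|\le e^m$, and
$|\nabla^2E_n|\le\delta^{4/3}/|x|$ for $|x|\ge1$. Here $\delta=\delta_1$ during the
first stage of the program and $\delta=\delta_2$ afterwards.
\item[(R3)] After $t^b_n$: $|\nabla E_n|+(|x|+\rho_nH_n)|\nabla^2E_n|\le1/m$, and
$r_n^{i-1}|\nabla^iE_n|\le1/m$ for $|x|\le r_n$, $i\le5$.
\end{itemize}
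Only (R3) applies to $n=0$.

Let $\mathcal K$ be the set of unknowns that satisfy these conditions. It is
nonempty by induction on the levels, since a prescribed jet at $0$ can be cut off at
radius $b_j$. It is convex, and compact for the product of the weak-$*$ topologies.
The bounds on second derivatives imply that the flow of $u$ and its differential
depend continuously on the point of $\mathcal K$. This holds uniformly on compact
time intervals, and up to $T$ along trajectories that stay away from $0$.

Put $\mathcal A(\rho,t)=A_0+\sum_{b_j>\rho}\nabla u_j(0,t)$. The \bfi{local
background} of level $j$ at an activation time $t_0$ is
$A(t')=\mathcal A(b_j,t)/s_j$ when $|t'|\le\eta^{-1/2}$ and $t\in[t_n^b,T)$. It is
$A_0$ for all other $t'$.

\begin{lemma}\label{structure}
Write $\sigma=\sigma(|x|,t)$. For every point of $\mathcal K$ and $0<|x|\le\eta$ the
following hold.\\
$(1)$ We have $|\nabla u(x)-\nabla u(x')|\le C\eta\sigma$ for $|x|\le|x'|\le e|x|$,
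and
\[
|u-(\nabla u)x|\le C\eta\sigma|x|,\qquad
|\nabla u-\mathcal A(|x|,t)|\le C\sqrt l\,\eta\sigma .
\]
If $|x|\ge r_n$ and $t\ge t_n^b$, then $|\nabla^2u|\le R^C\eta\sigma/|x|$.\\
$(2)$ The local background is within $\ve^2$ of $A_0$ at accelerating levels, and
within $C_1\ve$ of $A_0$ at steering levels. At turning levels with
$\theta\le1-C_3\ve$ it is within $C_1\ve e^{2C_2\theta}$ of $A^i_\theta$. At the
remaining levels it is within $C\ve$ of $A^i_1$.\\
$(3)$ We have $|\mathcal A(|x|,t)-\sigma A_0|\le\sigma/200$, unless some generation
has a turning level of radius larger than $|x|$ and an event of type 1 within $C$
core units of $t$.
\end{lemma}
\begin{pf}
(1) We have $\sigma_j\le C\sigma\max(1,|x|/b_j)^\eta$. The field $u_a$ contributes
$A_0+O(\eta)$, and the remainders contribute $O(1/m_0)$. Summing (L1) and (L2) over
$j$ gives the first and last bounds. Integration along a ray gives the second. For
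the third, chain (L1) inward when $b_j>|x|$ and outward when $b_j\le|x|$, ending with
(L2) in the latter case. The terms containing $R$ contribute $O(l^{-1/2}\eta\sigma)$
for each of $O(l)$ levels.

(2), (3) Sum (L4). At an accelerating level, $\int B_0\,d\pi_j$ differs from
$A_01_{t\ge\tau_j}$ by $O(e^{-s_j|t-\tau_j|/2})$, plus an error $o(1)$ present only for
$t\ge\tau_j$. The switching times are $1/s_j$ apart. So these transients, and the
tolerances of the levels not yet switched on, sum to $o(\sigma)$. Hence $A_0$ and
the accelerating levels give $\sigma A_0$ with an error at most $\ve^2\sigma/10$.

The steering levels of generation $n$ give at most $C_1\ve S_n/4$, and this defines
$C_1$. The tails of the steering, turning and cubic levels are $o(\sigma)$ at
distance at least $1/(2\eta)$ core units from their program. Distinct events are at
least $L_0$ apart. Near an event, the turning levels give a Riemann sum for
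$A^i_\theta-A_0$, and their tolerances sum to
$C_1\ve(e^{2C_2\theta}-1)+o(1)$. The last $C_3\ve/\eta$ of them add $O(\ve)$.
Finally, $|A^2_\theta-A_0|\le3\kappa$ and $|A^1_\theta-A_0|\le C\br t^{-2}$.
\end{pf}

\section{The construction of the levels}

\begin{proposition}\label{levels}
Take a point of $\mathcal K$, with velocity $u$, and any new values of the controls.
For each level $j$ there is an odd momentum $w_j$ on $[t^b_n,T)$, transported by $u$
and supported in $|x|\ge3c_0b_j$, such that $K*w_j$ satisfies {\rm(L1)--(L4)} with
the new controls. It depends continuously on these data in the supremum norm.
\end{proposition}
\begin{pf}
Fix an activation time $t_0$. Use units in which $b_j=s_j=1$ and $t_0=0$. Outside
$[t_n^b,T)$, extend $u$ by $A_0x$ and $\sigma$ by $1$. Let $A$ be the local
background and $\vt=\vt_1[A]$. Let $g$ be the profile in the table, where
$\delta=\ve^2$ in Lemma \ref{feedback}. By a fixed partition of unity we may assume
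that $g$ is supported in a ball $\mathcal B$ such that $3\mathcal B$ stays away from
$\nn^\perp\cup\R\ee$. We construct a nonlinear version of \eqref{wpm} on the set
\[
\mathcal T=3\mathcal B\ \text{ if }|\vt|>2\sqrt\eta,\qquad
\mathcal T=3\mathcal B+[0,3R^2]\,\ee\ \text{ otherwise}.
\]
In both cases $\mathcal T$ stays at a fixed distance from $\nn^\perp\cup\R\ee$.

\emph{Step 1: trajectories.} Let $X_t$ be a trajectory starting in $\mathcal T$, and
let $\nu=|\int_0^t\sigma(|X_s|,s)\,ds|$ count its \emph{turnovers}. For $|t|\le Cl$
the flow is $\eta R^C$-close in $C^1$ to the flow of $A$. So $|X_t|\ge3c_0$ for a
suitable $c_0$. At time $Cl$ the trajectory lies in the cone
$\mathcal C^+=\{|(x_2,x_3)|\le|x_1|\}$, and at time $-Cl$ it lies in the
complementary cone $\mathcal C^-$.

From then on the cones are preserved and the trajectory moves outward, as long as
$|\nabla u-\sigma A_0|\le\sigma/100$. By Lemma \ref{structure}(3) this bound persists.
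Indeed, a trajectory from an accelerating or steering level is already outside the
turning levels of its generation. Any other trajectory leaves them in $O(1/\eta)$
turnovers, long before the next event. Earlier generations have only events of type
2 after $t_n^b$. (That $|X_t|\le\eta$ in the original units is checked in Lemma
\ref{poly}.) Thus
\begin{equation}\label{rates}
R^{-C}e^{1.98\nu}\le|X_t|\le R^Ce^{2.02\nu}\ \ (t>0),\qquad
R^{-C}e^{0.98\nu}\le|X_t|\le R^Ce^{1.02\nu}\ \ (t<0).
\end{equation}
We also have $|\log(|X_t|/|X_0|)|\le3\nu+C$. Since $\sigma$ varies slowly,
\begin{equation}\label{clock}
\sigma_j(t)\ge c\,\sigma(|X_t|,t)\ge ce^{-C\eta\nu},\qquad
|t|\le C(1+\nu)e^{C\eta\nu}.
\end{equation}

\emph{Step 2: directions.} The linearized flow along the trajectory of $x$ defines
unit fields $\ee(x)$ and $\nn(x)$ as in Section 2. Put $\vt(x)=\nn(x)\cdot\ee(x)$. The
Riccati equations for these directions contract at a rate larger than $2\sigma$.
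Hence the directions at $x$ and $x'$ differ by at most
\[
C\int e^{-2\nu}\,|\nabla u(X_tx)-\nabla u(X_tx')|\,dt .
\]
By Lemma \ref{structure}(1), the fields $\ee,\nn,\vt$ have Lipschitz constants
$\eta R^C$. They oscillate by at most $C\eta$ on any part of $\mathcal T$ where $|x|$
varies by a bounded factor. The same comparison gives
\begin{equation}\label{angle}
\vt(x)=\vt_1[A^{(|x|)}]+O(\sqrt l\,\eta),
\end{equation}
where $A^{(\rho)}$ is defined like $A$, from $\mathcal A(\rho,t)$.

If $|\vt|\ge\sqrt\eta$, then $\vt(x)=\vt(1+o(1))$. If $|\vt|\le2\sqrt\eta$, then $t_0$
is an event of type 1, and the levels with radii in $[R,R^2]$ are turning levels
with $\theta\ge1-C\ve$. The zero in Lemma \ref{path} is simple, so by (L4) each of
these levels lowers $\vt_1$ by at least $c\eta$. There are about $l$ of them. By
\eqref{angle}, we get $|\vt(x)|\ge cl\eta$ either wherever $|x|\approx R$ or wherever
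$|x|\approx R^2$.

\emph{Step 3: the momentum.} Let $\chi_1\ge0$ be a bump function on $2\mathcal B$ that
equals $1$ on $\mathcal B$. For $\rho=R,R^2$ put
$\chi_\rho(x)=\rho^{-1}\int_\rho^{2\rho}\chi_1(x-s\ee)\,ds$. Let
$\chi=\chi_1+\beta(\chi_R+\chi_{R^2})$. Here $\beta\in[0,1]$ is a continuous function
of $\vt$, equal to $1$ for $|\vt|\le\sqrt\eta$ and to $0$ for $|\vt|\ge2\sqrt\eta$.
Along each integral curve of $\ee(x)$ that meets $\mathcal B$, put
\[
h_0=\ee(x)\cdot\nabla g,\quad I=\int h_0\vt(x)\,ds,\quad Q=\int\chi\vt(x)^2ds,\quad
h_1=-\chi\vt(x)I/Q .
\]
Since $\int h_0\,ds=0$, we have $|I|\le C\eta$. By Step 2, $Q\ge c(l\eta)^2$, and
$|\vt(x)|\le C\sqrt Q$ on the support of $\chi$. Hence $|h_1|\le C\chi/l$.

Let $f$ be the primitive of $(h_0+h_1)\vt(x)$ along these curves. It has compact
support by the choice of $h_1$. Moreover $f-\vt g$ has Lipschitz norm at most
$\eta R^C$. For the part coming from $h_1$, this holds because $I$ has Lipschitz norm
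$\eta R^C$ and $Q^{-1}\int^x\chi\vt^2$ has Lipschitz norm $R^C$. Define
\[
w^+=(h_0+h_1)\,\nn(x),\qquad w^-=w^+-df .
\]
Then $w^-$ annihilates $\ee(x)$. Both momenta differ from \eqref{wpm} by $h_1\nn$ and
a term $O(\eta R^C)$. Under transport, $w^+$ decays pointwise like $Ce^{-1.9\nu}$ for
$t>0$, and $w^-$ like $Ce^{-0.9\nu}$ for $t<0$.

Let $w_j$ be the odd part of $\eta\int w^+_t\,\pi_j(dt_0)$, in the original units.
Continuity follows from the formulas. In estimates we use $w^-$ for $t<0$.

\emph{Step 4: the bounds.} By \eqref{clock}, a spare factor $e^{-c\nu}$ is integrable
against $\pi_j$ and produces the factor $\sigma_j$. So it suffices to treat one
activation time and keep such a factor.

Condition (L3) follows from the mass bound. On bounded time intervals the signal is
$\Sg_Ag+o(1)$, and it is always $O(\br t^{-3})$. So it equals
$\Sg_Ag+o(1)\br t^{-2}$, and the same holds for $\Sg^3$. Now (L4) follows from Lemma
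\ref{structure}(2), Lemma \ref{feedback}, \eqref{gc}, and the Lipschitz dependence
of signals on $A$.

An odd pair of unit point momenta at $\pm y$ contributes at most
$C\min(|x|/|y|,|y|/|x|)$ to the left side of (L1). So unit mass starting at radius
$\rho$ contributes at most $Ce^{-0.9\nu}e^{3\nu/4}\phi_0(|x|/\rho)$. The mass starting
at radii $R$ and $R^2$ is $O(1/l)=o(l^{-1/2})$. This gives (L1), with a constant that
does not depend on the value of $C_0$ in the hypothesis.

The first bound in (L2) follows in the same way from oddness, \eqref{rates} and the
inequality $e^\nu\ge H_n$ of Lemma \ref{poly}. For the second, consider at time $t>0$
the set $V$ of particles that have made between $\nu$ and $\nu+1$ turnovers. Two of
them on a line parallel to $e_2$ have comparable radii. Backward in time their
difference stays in a narrow cone about $e_1^\perp$ and grows at a rate at least
$0.9\sigma$. So $V$ meets each such line in length at most $R^Ce^{-0.9\nu}$. Since
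$|V|\le R^C$,
\[
\int_V\frac{dy}{|x-y|}\le R^C\inf_{\rho>0}\big(\rho e^{-0.9\nu}+\rho^{-1}\big)
\le R^Ce^{-0.45\nu}.
\]
Thus $V$ contributes $R^Ce^{-2.3\nu}$ to the second derivative, and it lies within
radius $R^Ce^{2.02\nu}$. For $t<0$ use lines parallel to $e_1$. The contribution is
then $R^Ce^{-1.8\nu}$, within radius $R^Ce^{1.02\nu}$. Beyond twice these radii,
oddness gives the bound $R^Ce^{0.2\nu}|x|^{-2}$. In all cases we obtain
$R^Ce^{-0.1\nu}\varrho^{-21/20}$, with $C$ independent of $C_0$. This proves (L2).
\end{pf}

Let $W_n$ be the sum of the $w_j$ of generation $n$, extended by zero before
$t_n^b$. From now on constants may depend on $\eta$, unless we say otherwise. They
never depend on $n$.

\begin{lemma}\label{poly}
Let $m=m_n$, and form $W_n$ with the momenta $w^-$. It annihilates the image under
the flow of the constant field $e_1$ at time $t_n^b$. After $t_n^+$, each of its
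particles makes at most $C\log m$ turnovers, and $|W_n|\le m^C$ in the units
$\rho_n$, $1/S_{n-1}$. Before $t_n^+$, its particles lie in $\mathcal C^-$ and in the
core of generation $n-1$, and $e^\nu\ge H_n$. At all times they satisfy
$|x|\le m^C\rho_nH_n^{1.1}$. Here $C$ does not depend on the $q_i$.
\end{lemma}
\begin{pf}
The first claim holds because $u$ was extended by $A_0x$ before $t_n^b$. By
\eqref{rates}, a particle makes $O(\log m)$ turnovers in $r_n\le|x|\le\rho_n$. Outside
this region $\sigma\le S_{n-1}$, and \eqref{time} applies. This gives the bounds after
$t_n^+$. Before $t_n^+$ we have $\sigma=S_{n-1}$ in the core of generation $n-1$, and
a waiting step lasts $2L_0+2T_0$ turnovers. So $e^\nu\ge H_n$ and
$|x|\le m^C\rho_nH_n^{1.1}$ while the particle remains in that core. By
\eqref{scales} this radius is at most $m^C\delta_2^{1/2}r_{n-1}$, so it never leaves.
In particular $|x|\le\eta$ throughout, which closes the continuity argument of Step
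1.
\end{pf}

\section{The flow at the origin}

Consider the program $[t_n^-,t_n^+]$, in the core units of generation $n-1$, and put
$m=m_n$. Let $U$ be the sum of $u_a$ and of the levels and remainders of the
generations up to $n-1$. It is odd and bounded in $W^{5,\infty}$ on the unit ball.
Let $\Phi(t,s)$ be its linearized flow at $0$. We impose one equation for each
control.

\paragraph{Events.} Let $A$ equal $\nabla U(0,\cdot)$ on the window of an event of
type $i$, and $A_0$ elsewhere. The equation is
\begin{equation}\tag{Z1}
\vt_i[A]=0 .
\end{equation}
Put $\vt'=\partial_\theta\vt_i[A^i_\theta]|_{\theta=1}\neq0$. Summing (L4), with
$\ve$ small and $T_0$ large, gives $|\vt_i[A]-C_3\ve\vt'c'|\le C\ve$, with $C$
independent of $C_3$ and $\eta$. For large $C_3$, the quantity $\vt_i[A]/(C_3\ve\vt')$
is therefore within $1/4$ of $c'$.

Let $W$ be the matrix $\Phi$ of the window. Its leading minors of orders $1$ and $2$
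have the signs of $\vt_1$ and $\vt_2$. Under (Z1), exactly the $i$-th one vanishes.
The Bruhat decomposition gives
\[
W=b^-\Pi_i\,b^+ .
\]
Here $b^-$ and $b^+$ are lower and upper triangular with positive diagonal, and
$\Pi_i\in SO(3)$ is a signed transposition of the axes $i$ and $i+1$. The factors can
be chosen continuously on the Bruhat cell.

The possible $A$ lie in a compact convex set, namely a $C\ve$-neighborhood of $A^i_1$
on the window. If (Z1) fails, we define $b^\pm$ after inserting, at the time of the
event, the smallest rotation that annuls $\vt_i$. Then $b^\pm$ are continuous on this
whole set and bounded independently of $\eta$. By connectedness, $\Pi_i$ is constant.

\paragraph{Blocks.} For a block $[t,t+1]$ the equation is
\begin{equation}\tag{Z2}
\log\big(D(-1)\Phi(t+1,t)\big)-y=0 .
\end{equation}
On the $k$-th of the $L_0$ blocks just before a window, take
$y=-L_0^{-1}\Ad_{D(k-L_0-1)}\log b^+$. On the $k$-th block after it, take
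$y=-L_0^{-1}\Ad_{D(k-1)}\log b^-$. These adjoint actions do not expand the respective
triangular matrices, so $|y|\le\ve/4$. On other blocks $y=0$, with one exception
described below.

By (L4) and the definition of $B^c$, the left side of (Z2) is within $\ve/2$ of $c$.
Indeed, besides $y$ the errors are $O(\ve^2+T_0^{-2})$, a term that vanishes with
$\eta$, and at most $\ve/10$ from the steering tolerance.

Under (Z1) and (Z2), the matrix of a step $(i,L)$ is exactly $D(L_0)\Pi_iD(L-L_0)$. A
\bfi{cycle} consists of six steps of types $2,1,2,1,2,1$ with the same $L$. Put
$M=e^{2L}$. Then
\begin{equation}\label{double}
D(L)\Pi_2D(L)=\Pi_2\diag(M^2,M^{-1},M^{-1}).
\end{equation}
Since $\Pi_1\Pi_2$ is a signed three-cycle of determinant one, the matrix of a cycle
is the identity.

\paragraph{Letters.} A \bfi{letter} is one of the maps
\[
z\mapsto e^yz\quad(y\in\mathfrak{sl}_3,\ |y|\le\ve/4),\qquad
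z\mapsto z+az_1^3e_3\quad(|a|\le1).
\]
A linear letter is executed by a cycle with $L=3L_0$, using this $y$ in the first
block. A cubic letter is executed \bfi{at scale} $\delta$ by a cycle with
$M^7\approx m\delta^{-2}$, whose first event of type 1 is marked.

Let $F(t)$ be the linearized flow from the start of the cycle. Under (Z1) and (Z2),
$F(t)=O(t)\diag(M^{\mu_1},M^{\mu_2},M^{\mu_3})$ with $O^{\pm1}$ bounded. Up to errors
$\kappa$, the vector $\mu$ runs through the polygon
\begin{equation}\label{polygon}
(0,0,0)\to(2,-1,-1)\to(1,-2,1)\to(0,0,0).
\end{equation}
Conjugation by $F$ multiplies the monomials $z_1^3e_2$ and $z_1^3e_3$ by at most
$CM^7$. These factors decay exponentially away from the marked event $t_*$, until
they fall below $M^{5.01}$. All other cubic monomials are multiplied by at most
$CM^{5.01}$.

Let $\ee=\ee[A]$, which under (Z1) and (Z2) is parallel to $F(t_*)e_1$. Write
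$\ee_t=\Phi(t,t_*)\ee$. The last equation is
\begin{equation}\tag{Z3}
\frac16\int_{\rm cycle}\Phi(t_*,t)\nabla^3U(0,t)(\ee_t,\ee_t,\ee_t)\,dt
\mp\frac{a\,F(t_*)e_3}{\delta^2|F(t_*)e_1|^3}=0\pmod{\ee},
\end{equation}
where the upper sign is taken if $\Pi_2e_1=e_1$. It says that the total coefficient
of $z_1^3$ is $a\delta^{-2}e_3$ modulo $e_1$. We identify the nearby quotients
$\R^3/\R\ee$ by means of a fixed complement.

Assume (Z1) and (Z2). We claim that the left side of (Z3), divided by $c_0^2\eta$,
is within $1/2$ of $d$. The second term is $O(1/m)$. From the start of the cycle
until $L_0$ blocks before the next window of type 1, the weight in the integral is
at most $Ce^{-|t-t_*|}$, with $C$ independent of $\eta$. This is because $\ee_t$ lies
in the unstable cone before the event and in the stable cone after it. At later
times the weight is $O(1/M)$. By (L3), the levels other than the last cubic one
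contribute $O(C_0C_4^{-2})$, which is small if $C_4$ is large. The contributions of
$u_a$ and of the remainders tend to $0$ as $m_0\to\infty$. By (L4) and \eqref{gc}, the
cubic level contributes $d$, up to an error that is small with $\ve$ and $1/T_0$.
This proves the claim.

Let $\mathcal Z_n\subset\mathcal K$ be the closed set on which all the equations of
this program hold.

\begin{lemma}\label{letter}
Take a point of $\mathcal Z_n$ and $\delta\le m^{-1000}$. Suppose that
$|\nabla(u-U)|\le2\delta^{4/3}$ during the execution of a linear letter, or of a cubic
letter at scale $\delta$. In the variable $z=x/\delta$, on $|z|\le\delta^{-1/200}$, the
flow of $u$ over the cycle is $\delta^{1/4}$-close to the letter in $C^1$. At
intermediate times, its differential and the inverse of its differential are
bounded by $\delta^{-0.62}$.
\end{lemma}
\begin{pf}
Substitute $x=\delta F(t)z$. For a cubic letter we get $z'=z_1^3b(t)+E$, where
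$b\perp e_1$, $\int|b|\le Cm$ and $\int b=ae_3$. By \eqref{polygon} and Taylor's
formula,
\[
|E|+|\nabla E|\le C\big(\delta^2M^{5.01}\br z^3+\delta^4M^{11.01}\br z^5
+\delta^{4/3}M^{3.01}\br z\big).
\]
This is at most $\delta^{0.44}$ for $|z|\le\delta^{-0.02}$. The flow of $z_1^3b(t)$ is
the shear $z+z_1^3\int^tb$. On the initial ball it is bounded by $\delta^{-0.017}$,
with its derivatives and those of its inverse. Factor it out and integrate over a
time $O(\log(1/\delta))$. Since $|F^{\pm1}|\le\delta^{-0.6}$, both claims follow. For a
linear letter the cycle has bounded length and the nonlinear terms are
$O(\delta^2\br z^3)$.
\end{pf}

\section{Shears and solenoids}

A \bfi{word} is a product of letters. The next lemma produces very high frequencies
with short words.

\begin{lemma}\label{shear}
For each integer $q\ge0$ there is $C_q$ with the following property. Let $m\ge3$ be
odd, $0<\gamma\le1/m$, $i\neq i'$, and $f(s)=\sum_{j=1}^3a_j\sin(jm^qs)$ with
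$|a_j|\le1/\gamma$. There is a word of length at most $C_q(m+\log^2\gamma)$ that is
$\gamma$-close to $z\mapsto z+f(z_i)e_{i'}$ in $C^1$ on the unit ball, and whose
partial products have $C^1$ norm at most $\gamma^{-C_q}$ there. This remains true if
each letter is changed by at most $\gamma^{C_q}$ in $C^1$ on the ball of radius
$\gamma^{-C_q}$.
\end{lemma}
\begin{pf}
A matrix in $SL_3$ of norm at most $N\ge2$ is a word of length $O(\log N)$. Let $T_k$
be the Chebyshev polynomials. Since $z_1^2z_2$ is a combination of cubes of linear
forms in $z_1,z_2$, the map
\[
J(z)=(z_1,\ 2T_2(z_1)z_2-z_3,\ z_2)
\]
is a word. Conjugating $z\mapsto z+z_1(e_2+e_3)$ by $J^k$ gives
$z\mapsto z+T_{2k+1}(z_1)e_2+T_{2k-1}(z_1)e_3$. A commutator with
$z\mapsto z+az_2e_3$ then gives exactly
\begin{equation}\label{cheb}
z\mapsto z+aT_{2k+1}(z_1)e_3 ,
\end{equation}
with length $O(k+\log(2+|a|))$. For $|z_1|\le1+(k+1)^{-2}$, the partial products and
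their derivatives of any fixed order are polynomially bounded in $k$, $|a|$ and
$|z|$.

We prove the following by induction on $q$. For every fixed $A$ and
$|a|\le\gamma^{-A}$, the shear by $a\sin(jm^qz_1)$ is approximated within $\gamma^A$ in
$C^2$ on $\{|z_1|\le1,\ |z|\le\gamma^{-A}\}$ by a word of length $O(m+\log^2\gamma)$.
Moreover, the partial products are bounded by $\gamma^{-C}$ in $C^3$ on a
$\gamma^C$-neighborhood of this set.

For $q=0$, truncate the Chebyshev series of the sine after $O(\log(1/\gamma))$ terms
and use \eqref{cheb}. For the inductive step take $B\gg A+q$. Add
$\gamma^{-B}\sin(jm^{q-1}z_1)$ to $z_2$, with a precision much finer than $\gamma^B$.
Then add $\pm aT_m(\gamma^Bz_2)$ to $z_3$, using a linear conjugate of \eqref{cheb}.
Then undo the first shear. Since $T_m(\sin s)=\pm\sin ms$, this proves the claim.

The partial products preserve volume, so their inverses are also bounded by a power
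of $1/\gamma$. Stability under perturbation of the letters follows by telescoping.
\end{pf}

Let $\varphi$ be the angle about the $z_1$ axis, and put
$\zeta=\frac12(z_2^2+z_3^2)+iz_1$. In the coordinates $(\varphi,\zeta)$, volume is
Lebesgue measure. Let $\mathcal V$ be the solid torus $|\zeta-2|\le1$.

\begin{lemma}\label{solenoid}
For each integer $G\ge2$ there is a finite product $P_G$ of shears
$z\mapsto z+p(z_i)e_{i'}$, $\deg p\le2$, such that $\frac14P_G$ maps $\mathcal V$ into
its interior with degree $G$, and maps a cone field $|d\zeta|\le C_G\,d\varphi$
strictly into itself.
\end{lemma}
\begin{pf}
Let $E(x+iy)=x+iy/G$, and for $k\in\mathbb Z$ put
\[
f(\varphi,\zeta)=\Big(G\varphi,\ 32+e^{i\varphi}\big(2+E(e^{ik\varphi}(\zeta-2))\big)\Big).
\]
This is a volume preserving embedding of $\mathcal V$ into the interior of
$4\mathcal V$. The cone condition holds because $\frac14f$ expands $\varphi$ and
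contracts the fibers. The image of the core circle is a $(G,1)$ torus knot, hence
unknotted. Choose $k$ so that the framing is trivial. Then $f$ is isotopic to the
inclusion.

By rescaling and Moser's theorem with boundary (\cite{Ba}), the isotopy may be taken
volume preserving. Its generating field is a curl, since $H^2(\mathcal V)=0$. So it
can be approximated in $C^2$ by polynomial divergence free fields.

These fields form the Lie algebra generated by the $z_i^d\partial_{i'}$ with $d\le2$.
Indeed, the homogeneous divergence free fields of each degree form an irreducible
$\mathfrak{sl}_3$-module, and $[z_1^d\partial_2,z_1z_2\partial_3]=z_1^{d+1}\partial_3$.
The product formulas for sums and brackets of vector fields now approximate $f$ in
$C^1$ by products of our shears. The required properties are open.
\end{pf}

\section{The production of a generation}

Fix $n\ge1$, and put $m=m_n$, $N_1=m^{q_1}$ and $N_2=m^{q_3}$. In this section $o(1)$
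refers to $m\to\infty$. The symbol $P$ denotes a power of $m$ whose exponent is
independent of $q_1,\dots,q_4$.

Choose $G=G_n\to\infty$ so slowly that all constants attached to $P_G$ are at most
$\log m$. These include the number of shears, the cone opening, and the reciprocal
of the size of admissible perturbations. If $m_0$ is large, all the $G_n$ are as
large as we wish. In the core units of generation $n-1$, the program has four
stages.

\begin{itemize}
\item[(a)] \emph{Coiling.} In the variable $N_2x/\delta_1$, consider the points of
$(\frac\pi2+2\pi\mathbb Z)^3$ with first coordinate $\frac\pi2$ and $|x|\le\delta_1/2$.
Call them \bfi{sites}. Let $\ell_k=4^{k-m}/m$. For $k=0,\dots,m-1$, and for each
factor $p$ of $P_G$ in turn, take the combination of $\sin s$, $\sin2s$, $\sin3s$
whose $2$-jet at $\frac\pi2$ is that of $\ell_kp((s-\frac\pi2)/\ell_k)$. Execute the
corresponding shear at scale $\delta_1$, using Lemma \ref{shear} with
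$\gamma=16^{-m}$.
\item[(b)] \emph{Flattening.} Execute
$\diag(\delta_1^2/\delta_2^2,\ \delta_2/\delta_1,\ \delta_2/\delta_1)$ by $O(m)$ equal
linear letters.
\item[(c)] \emph{Wrinkling.} In the variable $Y=x/\delta_2$, execute at scale
$\delta_2$ the map $Y\mapsto Y+\psi e_1$, where
$\psi=\frac1{10}(\sin N_1Y_2+\sin N_1Y_3)$. Use Lemma \ref{shear} twice, with
$\gamma=N_1^{-5}$.
\item[(d)] \emph{Waiting.} Perform the $k_n$ waiting steps.
\end{itemize}
There are $O(m^3\log m)$ letters, each of duration $O(m)$. So the program is shorter
than $m^5$, as required. On $\mathcal Z_n$, conditions (R1) and (R2) give the
hypothesis of Lemma \ref{letter}. Since $q_2\gg q_1$ and $q_4\gg q_3$, the resulting
errors are admissible in Lemma \ref{shear}.

We write $X_*w$ for the transport by $u$ of a momentum $w$ given at time $0$.

\begin{proposition}\label{production}
For every point of $\mathcal Z_n$ there is an odd smooth momentum $w$, supported in a
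fixed compact subset of $\Omega$, with
\begin{equation}\label{smooth}
\|w\|_{C^k}\le C_ke^{C(k+1)m}G^{-m}\qquad(k\ge0),
\end{equation}
such that $K*(X_*w-W_n)$ satisfies {\rm(R1)--(R3)} with the right sides halved.
\end{proposition}
\begin{pf}
\emph{Step 1: seeds.} At time $t_n^-$, place a copy of $\ell_0\mathcal V$ at each site.
Give it the vorticity $\chi(\zeta)\partial_\varphi$ of unit flux, where $\chi\ge0$ is
a fixed bump function supported in the interior. Its size is at least $e^{-Cm}$.

We have $\int_0^{t_n^-}\|\nabla u\|_\infty dt\le Cm_{n-1}^5=o(m)$, and
$\|\nabla^2u\|_\infty\le e^{o(m)}$ on this interval. So the flow from $0$ to $t_n^-$
and its inverse have $W^{2,\infty}$ norms at most $e^m$. Pull a compactly supported
momentum of the ring back to time $0$, and mollify it at scale $e^{-Cm}$. We obtain a
\bfi{seed} with $C^k$ norms at most $C_ke^{C(k+1)m}$. At time $t_n^-$ its vorticity is
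supported in the solid torus, and has relative uniform error at most $1/m$.

\emph{Step 2: the rings at birth.} In coordinates centered at any site and scaled by
$\ell_k$ and $\ell_{k+1}$, the $k$-th round of (a) is $m^{-1/2}$-close to $\frac14P_G$
in $C^1$. After $m$ rounds the vorticity $q$ therefore lies in $\ell_m\mathcal V$. In
the coordinates of $\mathcal V$,
\begin{equation}\label{flux}
\int\operatorname{Re}\zeta\ d\varphi(q)\ge G^m,\qquad
\|q\|_{L^1}\le G^m(\log m)^C .
\end{equation}
For the unperturbed ring this follows from the cone condition and the identity
$\int d\varphi(q)=2\pi G^m$. The perturbation is harmless. Indeed, adding or
subtracting it from $m^{-1/2}\partial_\varphi$ gives a vector in the cone, so its
image is dominated by that of $m^{-1/2}\partial_\varphi$. By \eqref{cone}, the first
integral in \eqref{flux} is the first component of the total momentum.

Rescale each letter of (b) by its expansion factor. It becomes a contraction of the
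first coordinate, up to an error $O(\delta_2^{1/4})$ in $C^1$. Hence the map
$x/\delta_1\mapsto Y$ given by (b) is $Cm\delta_2^{1/4}$-close in $C^1$ to the
projection on the last two coordinates. After (c), the plane of the sites has become
a surface
\[
\Sigma=\{Y_1=\psi+\tilde\psi\},\qquad\|\tilde\psi(Y_2,Y_3)\|_{C^1}=o(1).
\]
By \eqref{cone} and \eqref{flux}, the total momentum of each ring at birth is a
nonzero multiple of
\begin{equation}\label{covector}
N_1^{-1}\big(d\psi+O(1)\big).
\end{equation}
The ring is equivalent to a measure whose mass is at most $(\log m)^C$ times the
length of this total momentum.

\emph{Step 3: the waiting stage.} At $k$ steps before $t_n^+$, use the coordinate
$z^{(k)}=\Pi_2^kx/(m^{q_0}\rho_n\lambda^k)$, where $x$ is now in the original units.
By \eqref{scales}, $z^{(k_n)}=Y$. By \eqref{double}, (L2) and (R3), on the ball of
radius $2$ the backward step is
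\[
z^{(k)}=\diag(\lambda^{-3},1,1)\,z^{(k-1)}+f_k(z^{(k-1)}),
\]
where
\[
|\nabla f_k|\le m\lambda^{-k/4}+C/m,\qquad|\nabla^2f_k|\le P .
\]
Let $k_*$ be the least integer with $\lambda^{k_*}\ge m^8$, and put $z=z^{(k_*)}$. By
Lemma \ref{poly}, $W_n$ lies in $|z|\le1/10$ if $q_0$ is large. Since
$k_n=O(\log m)$, the errors $\nabla f_k$ with $k>k_*$ sum to $o(1)$. Therefore
\[
Y=(0,z_2,z_3)+o(1)\quad\text{in }C^1(|z|\le1).
\]
We label particles by $a=(z_1,\ Y_2+Y_3,\ Y_2-Y_3)$.

At any time $t\ge t_n^b$ use the variable $\bar x=x/(\rho_nH_n(t))$. On a
$P^{-1}$-neighborhood of the particles of $W_n$, the following bounds hold. The map
$a\mapsto\bar x$ is $P$-Lipschitz. The birth position $Y$, as a function of $\bar x$,
has two derivatives bounded by $P$. The particles lie in $|\bar x|\le P$, at distance
at least $1/P$ from the core of generation $n$. For $k\ge k_*$ these bounds follow from
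the recursion, and at later times from Lemmas \ref{poly} and \ref{structure}.

At birth $W_n$ annihilates $e_1$. Hence, as a measure in the labels,
\begin{equation}\label{ideal}
W_n(t)=H_n^{-1}\big(p_2\nabla_{\bar x}a_2+p_3\nabla_{\bar x}a_3\big)\,da,
\end{equation}
with functions $|p_i(a)|\le P$ that do not depend on time.

\emph{Step 4: amplitudes.} Put $h=2\pi/N_1$. In the labels, $\Sigma$ has the equation
\[
\sin(N_1a_2/2)\cos(N_1a_3/2)=\text{a function of $C^1$ norm }o(1).
\]
Divide the label space into suitably placed cubes of side $h$. Each cube contains two
patches of $\Sigma$, of sides comparable to $h$, on which \eqref{covector} is
comparable to, and nearly parallel to, $\pm da_2$ and $\pm da_3$ respectively. Its
$dY_1$ component is $O(h)$.

Give the rings whose sites lie in one patch total momenta of equal length and sign.
Choose the two amplitudes of each cube so that the $da_2$ and $da_3$ components add up
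to the integrals of $p_2$ and $p_3$ over the cube. Give all other rings amplitude
zero. Let $w$ be the odd part of the resulting combination of seeds. Since $u$ and
$W_n$ are odd, we may estimate before taking the odd part.

The rings of one cube have mass at most $Ph^3/H_n$. Their final fluxes are at most
$m^C$. So by \eqref{flux} the seeds have amplitudes at most $m^CG^{-m}$. This proves
\eqref{smooth}, and also (R1) when $G$ is large.

\emph{Step 5: proof of} (R2). We use \eqref{cone} at the ends of letters. During (a),
the mass there is at most $e^{Cm}\delta_1^2$, with $C$ independent of $q_4$. So it is
at most $\delta_1^{1.99}$. At birth the mass is at most $P\lambda^{-k_n}\le P\delta_2^5$.
During (b) the rings grow at constant flux, and the word in (c) distorts by a power of
$N_1$. So during (b) and (c) the mass at the ends of letters is at most $\delta_2^4$.

Within a cycle the mass grows by at most $\delta^{-0.62}$, and the rings remain in
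$|x|\le1/2$. The $L^1$ norm of the vorticity is at most $m^C$ throughout. Now (R2)
follows from \eqref{K}.

\emph{Step 6: proof of} (R3). Let $P'$ denote powers of $m$ whose exponent may depend
on $q_1,q_2$, but not on $q_3$. In the labels, and at each time in $\bar x$, the
occupied sites lie on a $P'$-bi-Lipschitz image of a planar lattice of spacing
$1/N_2$. Each ring has diameter at most $P'/N_2$ and mass at most $P'/N_2^2$, and its
vorticity has $L^1$ norm at most $P'/N_2$.

On each patch the density of sites is constant up to a bounded factor. Indeed, at
birth it is comparable to $N_2^2/N_1$. The flow preserves volume, and the gradient of
$Y_1-\psi-\tilde\psi$ is comparable to $N_1$ both in $Y$ and in $a$. So the area
Jacobian from $Y$ to $a$ is constant up to a bounded factor.

Put $\rho_*=N_2^{-1/2}$. Since $(a_2,a_3)$ is a $P$-Lipschitz function of $\bar x$,
counting patches shows that the rings in a ball of radius $\rho\ge\rho_*$ have mass at
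most
\begin{equation}\label{frostman}
P(h\rho+\rho^2).
\end{equation}
For $W_n$ the bound is $P\rho^2$, for all $\rho$.

We estimate $\nabla^2K*(X_*w-W_n)$ in the variable $\bar x$ by splitting according to
distance. The rings within distance $\rho_*$ contribute at most $P'\rho_*$. To see
this, use the second bound in \eqref{K} for the nearest $P'$ rings, and sum the first
bound over the lattice for the others. By \eqref{frostman}, everything else within
distance $h^{1/3}$ contributes at most $P(h\log N_2+h^{1/3})$.

The rest of the kernel, cut off smoothly, has Lipschitz constant $Ch^{-2/3}$. On each
cube, $\bar x$ and $\nabla_{\bar x}Y$ oscillate by at most $Ph$. The $da_2$ and $da_3$
components cancel against \eqref{ideal}, and the $dY_1$ component has relative size
$O(h)$. The size of the rings adds an error $P'/N_2$. So this part is at most
$Ph^{1/3}$.

For $q_3\gg q_2$ the total is at most $Ph^{1/3}$. The same argument bounds
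$\nabla K*(X_*w-W_n)$. Away from the supports only the cancellation on cubes is
needed. It gives the decay $Ph/|\bar x|$ of the second derivative for large $\bar x$,
and the bounds on five derivatives in the core. Since $P$ does not depend on $q_1$,
condition (R3) follows for $q_1$ large.
\end{pf}

\section{Proof of the main theorem}

We define a continuous map of $\mathcal K$ into itself.

\emph{Controls.} Normalize (Z1), (Z2) and (Z3) as in Section 5. Subtract from each
control the left side of its equation, and project the result onto the range of
that control.

\emph{Levels.} Replace $u_j$ by $K*w_j$ from Proposition \ref{levels}, formed with the
new controls.

\emph{The ambient field.} For $t\ge0$ replace $u_a$ by $K*X_*w_a$. The velocity is
uniformly Lipschitz near the support of $w_a$, and $T\le C/m_0$. So the condition on
$u_a$ holds.

\emph{Remainders.} Let $n\ge1$. A momentum given by Proposition \ref{production} at a
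point of $\mathcal Z_n$ still yields (R1)--(R3) on a neighborhood of that point. This
follows from the continuity of $W_n$ and of the transported vorticity in the supremum
norm. Cover the compact set $\mathcal Z_n$ by finitely many such neighborhoods, with
momenta $w_{n,i}$. Take subordinate continuous functions $\phi_{n,i}\ge0$ whose sum
is at most $1$, and equal to $1$ on $\mathcal Z_n$. For $t\ge0$ replace $E_n$ by
\[
\sum_i\phi_{n,i}\,K*(X_*w_{n,i}-W_n).
\]
For $n=0$ do the same with $\mathcal Z_0=\mathcal K$, taking for the $w_{0,i}$
sufficiently fine mollifications of the continuous momentum $W_0(0)$.

\medskip

By the Schauder-Tychonoff theorem this map has a fixed point. By the estimates of
Section 5, the projections in (Z1) and (Z2) are inactive, so these equations hold at
the fixed point. The same is then true of (Z3). Thus the fixed point lies in every
$\mathcal Z_n$. The momenta $W_n$ cancel in the sum that defines $u$, and on
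$\Omega\times[0,T)$ we obtain
\[
u=K*X_*w_0,\qquad w_0=w_a+\sum_{n,i}\phi_{n,i}\,w_{n,i}.
\]
Since $G_n\to\infty$, the bound \eqref{smooth} shows that $w_0\in C_c^\infty$. The
transported momentum stays in $\Omega$, so the same formula defines a solution of
\eqref{E} on the whole domain.

On compact subintervals of $[0,T)$, $u$ is bounded in $W^{2,\infty}$. If it is bounded
in $W^{k,\infty}$, then $X_*w_0$ is bounded in $W^{k-1,\infty}$, and by \eqref{K} the
field $u$ is bounded in $W^{k+1,\infty}$. Hence the momentum is smooth with compact
support, and $u$ is a smooth $H^\infty$ solution on $[0,T)$.

Finally, by Lemma \ref{structure}, we have $|\nabla u(0,t)|\ge S_n$ during the pauses
of generation $n$. Each of these pauses lasts $1/(\eta S_n)$, and there are infinitely
many generations. Therefore $\int_0^T|\nabla u(0,t)|\,dt=\infty$. This proves Theorem
\ref{main}.\hfill$\blacksquare$

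\end{document}
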